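\documentclass[12pt]{amsart}
\usepackage{a4,amsfonts,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}\newcommand{\HH}{\mathbb H}
\newcommand{\A}{\mathcal A}\newcommand{\B}{\mathcal B}\newcommand{\LL}{\mathcal L}
\newcommand{\sz}[1]{\langle #1\rangle}
\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}\newcommand{\fe}{\mathfrak e}\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}\newcommand{\fn}{\mathfrak n}\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}\newcommand{\fs}{\mathfrak s}\newcommand{\ft}{\mathfrak t}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{The largest prime factor of a quadratic sequence}
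\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $\text{l.c.m.}\{n^2+1:\ n\le x\}$ has a prime factor greater than $x^{7/4}$ for all large $x$. In particular, $n^2+1$ has a prime factor greater than $n^{7/4}$ infinitely often.
\end{abstract}
\maketitle

\section{Introduction}
Let $L_x=\text{l.c.m.}\{n^2+1:\ n\le x\}$. Cilleruelo \cite{C} proved that $\log L_x=x\log x+Bx+o(x)$, with a similar formula for every irreducible quadratic. The primes $p\le x$ contribute only $O(x)$, so the main term comes from the large primes. His argument finds their total contribution without locating them.

These primes are expected to reach the order $x^2$. How far they can be proved to reach is a question that goes back to Chebyshev. Hooley \cite{H2} found a prime factor of $L_x$ greater than $x^{1.1}$. The exponent was raised to $1.202$ by Deshouillers and Iwaniec \cite{DI}, to $1.2182$ by de la Bret\`eche and Drappeau \cite{BD}, to $1.279$ by Merikoski \cite{M}, to $1.3$ by Pascadi \cite{P} and to $1.312$ by Grimmelt and Merikoski \cite{GM}. The best value known to us is $1.317$, due to Li \cite{Li}.

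\begin{thm}\label{main}
For every sufficiently large $x$ there is an integer $n\le x$ such that $n^2+1$ has a prime factor greater than $x^{7/4}$.
\end{thm}

The works above count the multiples of large moduli among the numbers $n^2+1$. Our main ingredient is information of another kind: when $n^2+1$ is written as a product of two numbers of about the same size, their large prime factors are independent.

To state it, let gothic letters denote nonzero ideals of $\Z[i]$ and let $N$ be the norm. Put $\LL=\sqrt{\log x}$ and $I=(xe^{-\LL},x]$. For a function $\Phi$ on ideals we compare
$$\A(\Phi)=\frac1\LL\sum_{n\in I}\frac{\Phi((n+i))}n\qquad\text{and}\qquad
\B(\Phi)=\frac{12}{\pi^3\LL}\sum_{x^2e^{-2\LL}<N\fn\le x^2}\frac{\Phi(\fn)}{N\fn}.$$
Fix a smooth even function $V\ge0$, supported in $[-1,1]$, with $\int V=1$. For a function $H$ of two ideals write
$$\Phi_H(\fn)=\sum_{\fa\fb=\fn}V\Bigl(\log\frac{N\fa}{N\fb}\Bigr)H(\fa,\fb).$$

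\begin{thm}\label{bal}
Fix $\eta>0$. Let $F$ and $G$ be real functions on ideals, bounded by $1$, which depend only on the part of an ideal composed of primes of norm greater than $x^\eta$. If $H(\fa,\fb)=F(\fa)G(\fb)$, then
$$\A(\Phi_H)=\B(\Phi_H)+o(1)$$
as $x\to\infty$, uniformly in $F$ and $G$.
\end{thm}

Let $F=G$ be the indicator of the ideals with no prime factor of norm above $x^\eta$. These ideals have positive density, so $\B(\Phi_H)\gg_\eta1$. The divisor bound then gives the following result. For $\eta>4/5$ Harman \cite{Ha2} obtained a positive proportion.

\begin{cor}
For every $\eta>0$ there are $x^{1-o(1)}$ integers $n\le x$ such that $n^2+1$ has no prime factor greater than $x^\eta$.
\end{cor}

In \S2 and \S3 we deduce Theorem \ref{main} from Theorem \ref{bal}. We sieve for primes after setting aside a cofactor with many divisors, as Heath-Brown \cite{HB} did for integers in short intervals. The sieve is Harman's \cite{Ha}, written in the manner of Ford and Maynard \cite{FM}. Divisors are treated by the Fourier method described in \cite{HT}.

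Theorem \ref{bal} is proved in \S4. We adapt Tao's entropy decrement argument \cite{T}, in the conditional form of Tao and Ter\"av\"ainen \cite{TT}, to the primitive lattice points of a disc ordered by angle. We combine it with the method of Matom\"aki and Radziwi\l\l\ \cite{MR}, which J\"arviniemi and Ter\"av\"ainen \cite{JT} have used in Gaussian sectors. Small prime factors are also exploited in recent work on shifted primes \cite{O} and on Chowla's conjecture \cite{Lic}. No result of these last two papers is needed here.

\section{Proof of Theorem \ref{main}}
\subsection{Preliminaries}
The \emph{size} of $\fa$ is $\sz\fa=\log N\fa/\log x$. An ideal is \emph{$y$-smooth} if all its prime factors have norm at most $y$, and \emph{$y$-rough} if none has. An ideal or Gaussian integer is \emph{primitive} if no rational integer greater than $1$ divides it. The letter $\fl$ denotes a prime ideal and $\tau$ counts ideal divisors.

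Let $\rho(d)$ be the number of roots of $n^2+1$ modulo $d$. It is also the number of primitive ideals of norm $d$. The norm maps the ideal divisors of $n+i$ bijectively onto the positive divisors of $n^2+1$.

We use the fundamental lemma of the sieve \cite[Lemma 6.3]{IK} in $\Z$ and in $\Z[i]$. It implies, for $y\le x^{1/2}$, $u\ge\frac12\log x$ and $\Delta\ge(\log x)^{-3}$, that
\begin{equation}\label{rough}
\sum_{\substack{\fc\ y\text{-rough}\\ u<\log N\fc\le u+\Delta}}\frac1{N\fc}\ll\frac{\Delta}{\log y}.
\end{equation}
We also need the following estimate. See \cite[Chapter 4]{K} for an exposition.

\begin{thm}[Iwaniec \cite{I}]\label{iw}
Let $R(t,d)=\#\{n\le t:\ d\mid n^2+1\}-t\rho(d)/d$. If $\vartheta>0$ is fixed and $|b_k|\le1$ is supported on squarefree integers, then
$$\sum_{m<t^{1-4\vartheta}}\Bigl|\sum_{\substack{k<t^{1/15-\vartheta}\\(k,m)=1}}b_kR(t,mk)\Bigr|\ll t^{1-\vartheta}.$$
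\end{thm}

Next we extend Theorem \ref{bal} to a wider class of $H$. Given $\eta>0$, list the sizes exceeding $\eta$ of the prime factors of $\fa$ and of $\fb$, with multiplicity and in decreasing order. This gives a vector in $\R^k\times\R^l$. Call a bounded function $H$ \emph{tame} if there are a fixed $\eta$ and fixed finite sets of hyperplanes in these spaces with the following property. On the pairs counted by $\A$ and $\B$, the value $H(\fa,\fb)$ depends only on the cell containing the vector, unless the vector is within $o(1)$ of a hyperplane.

\begin{lem}\label{tame}
If $H$ is tame then $\A(\Phi_H)=\B(\Phi_H)+o(1)$.
\end{lem}
\begin{proof}
Divide the spaces into cubes of a small fixed side $s$. Theorem \ref{bal} applies to the indicator of each cube, and $H$ is constant on the cubes at distance more than $s$ from the hyperplanes. There are $O(s^{1-k-l})$ other cubes in $\R^{k+l}$. Each has $\B$-mass $O(s^{k+l})$, because $\sum1/N\fl\ll_\eta s$ over an interval of sizes of length $s$ above $\eta$. By Theorem \ref{bal} their $\A$-mass is the same up to $o(1)$. Now let $s\to0$.
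\end{proof}

\subsection{The weights}
We choose a small constant $\sigma\le10^{-3}$ and put $K=\sigma/4$, $\delta=\sigma/16$. Then we choose a small $\eps<K/8$ and put $y=x^\eps$. Then we choose a large integer $r$, and finally $x\to\infty$. In this section implied constants depend only on $\sigma$ unless indicated. Four letters are reserved:
\begin{itemize}
\item $\fs$ is $y$-smooth and $\sz\fs\le\delta$;
\item $\fq=\fq_1\cdots\fq_r$, with $\fq_j$ prime and $2^{-j}K<\sz{\fq_j}\le(2^{-j}+4^{-r})K$;
\item $\fp$ is prime and $1/20<\sz\fp\le1/20+\sigma/2$;
\item $\ft$ is a product of primes of sizes in $(K/8,K/4]$, and $1/5-2\sigma<\sz\ft\le1/5-3\sigma/2$.
\end{itemize}
The factors $\fp\ft$, $\fq$ and $\fs$ will serve to balance a factorization with increasing precision. We have $\sum1/N(\fp\ft)\asymp1$, and $\Omega=\sum1/N\fq$ tends to a positive limit depending on $r$.

For a function $\Theta$ supported on $y$-rough ideals put
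$$\Theta^*(\fn)=\sum_{\fn=\fs\fq\fp\ft\fm}\tau(\fs)\Theta(\fm).$$
Here $K/2\le\sz{\fs\fq}\le5\sigma/16$. So, when $\sz\fn=2+o(1)$,
\begin{equation}\label{sizem}
7/4+\sigma/2\le\sz\fm\le7/4+2\sigma.
\end{equation}
It is therefore enough to prove that $\A(\Theta^*)>0$ when $\Theta$ is the indicator of the prime ideals.

Let $a=3/4+2\sigma$, $b=1-\sigma$ and $\zeta=b-a$. Call $\fm$ \emph{good} if it has a divisor of size in $[a,b]$, and \emph{bad} otherwise. Put $\beta(\fd)=\mu(\fd)$ if $\fd$ is $y$-rough, $\sz\fd<a$, and at most one prime factor of $\fd$ has size at least $\zeta$. Put $\beta(\fd)=0$ otherwise. For $y$-rough $\fm$ define
$$\Theta_0(\fm)=\sum_{\fd\mid\fm}\beta(\fd),\qquad\Theta_1=\Theta_0\,1_{\rm good},\qquad\Theta_2=\Theta_0-\Theta_1.$$

\begin{lem}\label{minor}
Let $\fm$ be $y$-rough and satisfy \eqref{sizem}. If $\fm$ is bad and has no prime factor of size less than $\zeta$, then
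$$\Theta_2(\fm)=1-\#\{\fl\mid\fm:\ \sz\fl<a\}.$$
Otherwise $\Theta_2(\fm)=0$. In particular $\Theta_2(\fm)\le1_{\fm\ \rm prime}$.
\end{lem}
\begin{proof}
Let $\fm$ be bad and let $\fm_1$ be its part composed of primes of size less than $\zeta$. Let $\fc$ be either $(1)$ or a prime factor of $\fm$ of size in $[\zeta,a)$. If we multiply $\fc$ by the primes of $\fm_1$ one at a time, the size cannot jump over $[a,b]$. Hence $\sz{\fc\fm_1}<a$. The terms $\fd=\fc\fd_1$ with $\fd_1\mid\fm_1$ thus add up to $\mu(\fc)1_{\fm_1=(1)}$, which gives the formula. A composite $\fm$ has a prime factor of size at most $\sz\fm/2<b$, and if $\fm$ is bad that size is less than $a$.
\end{proof}

\subsection{Small divisors}
Put $h(\fe)=\prod_{\fl\mid\fe}(1+2/N\fl)$ and $Z=\prod_{N\fl\le y}(1-1/N\fl)^{-1}\asymp\log y$. For primitive $\fe$ of norm $e$ put
$$v(\fe)=\prod_{p\le y}\Bigl(1-\frac{\rho(ep)}{p\rho(e)}\Bigr)\ll\frac{h(\fe)}{\log y},$$
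and let $v(\fe)=0$ if $\fe$ is not primitive.

\begin{lem}\label{sift}
Let $I'\subset I$ be an interval, and let $\mathcal P$ consist of the $\fp$ with norm in some interval. Let $0\le\gamma(\fe)\le x^{o(1)}$ be supported on $\sz\fe\le0.96$ and depend, for primitive $\fe$, only on $N\fe$. Then
\begin{multline*}
\sum_\fe\gamma(\fe)\sum_{\fp\in\mathcal P}\#\{n\in I':\ (n+i)=\fe\fp\fc,\ \fc\text{ is $y$-rough}\}\\
=\bigl(1+O(e^{-\delta/\eps})\bigr)|I'|\sum_\fe\frac{\gamma(\fe)v(\fe)}{N\fe}\sum_{\fp\in\mathcal P}\frac1{N\fp}+O(x^{1-1/300}).
\end{multline*}
\end{lem}
\begin{proof}
Pass to the norms $e$ and $p$; inert $\fp$ are negligible. Sift $(n^2+1)/ep$ with the upper and lower weights $\lambda^\pm_d$ of the fundamental lemma, of level $x^\delta$. The densities $\rho(ed)/d\rho(e)$ satisfy the condition for dimension $2$ uniformly in $e$, so the same weights serve for all $e$.

The remainders are $\sum\gamma(e)\lambda_d^\pm R(t,edp)$, where $t$ is an endpoint of $I'$ and $ed\le x^{0.97}$. For $p\nmid e$ we apply Theorem \ref{iw} with $\vartheta=1/200$ and $k=p$. The terms with $p\mid e$ contribute $O(x^{0.97+o(1)})$ to the remainders, since $|R(t,d)|\le\rho(d)$, and $O(x^{0.95+o(1)})$ to the main terms.
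\end{proof}

\begin{lem}\label{typeI}
We have $\A(\Theta_0^*)-\B(\Theta_0^*)\ll e^{-\delta/\eps}\,\Omega\log x$.
\end{lem}
\begin{proof}
Let $\Gamma=\sum\beta(\fd)/N(\fq\fp\ft\fd)$. The same sum with $|\beta|$ is $O(\Omega/\eps)$. We show that both averages equal $6\pi^{-2}Z\Gamma$ up to the stated error. By Rankin's trick, the sum of $\tau h/N$ over the $y$-smooth ideals of size greater than $\delta$ is $O(e^{-\delta/\eps}Z^2)$. Hence the condition $\sz\fs\le\delta$ may be dropped from the main terms.

For $\A$ we apply Lemma \ref{sift} and partial summation, with $\fe=\fs\fq\ft\fd$, to the positive and negative parts of $\beta$. The primes of $\fq\ft\fd$ have norm at least a fixed power of $x$, so $v(\fe)$ may be replaced by $v(\fs)$ at a cost $o(1)$. The main term is $\Gamma\sum\tau(\fs)v(\fs)/N\fs$. Now $v(\fs)/N\fs$ is the density of the $n$ for which the $y$-smooth part of $(n+i)$ is $\fs$. The completed sum is therefore the mean number of $y$-smooth divisors of $(n+i)$, namely
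$$\sum_{\fc\ y\text{-smooth, primitive}}\frac1{N\fc}=\Bigl(\frac6{\pi^2}+o(1)\Bigr)Z.$$

For $\B$, the fundamental lemma shows that the sum of $1/N(\fm/\fd)$ over its range is $(1+O(e^{-\delta/\eps}))\frac\pi4\cdot2\LL/Z$. The completed sum of $\tau(\fs)/N\fs$ is $Z^2$, and $\frac{12}{\pi^3}\cdot\frac\pi2=\frac6{\pi^2}$.
\end{proof}

\subsection{The divisors of the smooth part}
Put $\Lambda=K\log x$ and
$$\varphi_\fs(u)=\frac1{\tau(\fs)}\sum_{\fs=\fs'\fs''}V\Bigl(u+\log\frac{N\fs'}{N\fs''}\Bigr),\qquad
d(\fs)=\sup_{|t|\le2^{1-r}\Lambda}\int|\varphi_\fs(u+t)-\varphi_\fs(u)|\,du.$$
The function $\varphi_\fs$ is an even probability density supported in $[-\Lambda/2,\Lambda/2]$.

\begin{lem}\label{div}
We have $\displaystyle\sum_\fs\frac{\tau(\fs)h(\fs)d(\fs)}{N\fs}\ll_\eps2^{-r/12}(\log x)^2$.
\end{lem}
\begin{proof}
Let $\Pi_\fs(t)=\prod_{\fl\,\|\,\fs}\cos^2(t\log N\fl)$. By Cauchy's inequality and Plancherel's theorem,
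$$d(\fs)^2\ll\log x\int\min(1,2^{-r}|t|\log x)^2\,|\widehat V(t)|^2\,\Pi_\fs(t)\,dt.$$
The range $|t|\le1/\log y$ contributes $O_\eps(2^{-r})$ to $d(\fs)$. Split the rest into dyadic ranges $T<|t|\le2T$. There the prime ideal theorem and partial summation give
\begin{align*}
\sum_{e^{1/T}<N\fl\le y}\frac1{N\fl}&=\log(T\log y)+O(\log(2+T)),\\
\sum_{e^{1/T}<N\fl\le y}\frac{\cos(2t\log N\fl)}{N\fl}&\ll\log(2+T).
\end{align*}
Let $\omega(\fs)$ count the $\fl\,\|\,\fs$ with $N\fl>e^{1/T}$, and let $\E$ denote summation over $\fs$ with the weight $\tau(\fs)h(\fs)/(Z^2N\fs)$. Bounding the sums by Euler products, we find
$$\E\,2^{-\omega/2}+\E\,2^{\omega/2}\Pi_\fs(t)\ll(2+T)^{O(1)}(T\log y)^{\sqrt2-2}.$$
By Cauchy's inequality,
$$\E\Bigl(\int_{T<|t|\le2T}\Pi_\fs(t)\,dt\Bigr)^{1/2}\ll(2+T)^{O(1)}T^{1/2}(T\log y)^{\sqrt2-2}.$$
The decay of $\widehat V$ absorbs the factor $(2+T)^{O(1)}$. Thus
$$\E\,d(\fs)\ll_\eps2^{-r}+\sum_T\min(1,2^{-r}T\log x)(T\log x)^{\sqrt2-3/2}\ll_\eps2^{-r(3/2-\sqrt2)},$$
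and $3/2-\sqrt2>1/12$.
\end{proof}

Now define
$$\varphi_{\fs,\fq}(u)=2^{-r}\sum_{\fq=\fq'\fq''}\varphi_\fs\Bigl(u+\log\frac{N\fq'}{N\fq''}\Bigr),\qquad
E_{\fs,\fq}(u)=|2\Lambda\varphi_{\fs,\fq}(u)-1|\,1_{|u|\le\Lambda/2}.$$
Divide $[-\Lambda,\Lambda]$ into $2^r$ equal intervals. Their midpoints are the numbers $\sum_j\pm2^{-j}\Lambda$, and each is within $2^{-r}\Lambda$ of the corresponding $\log(N\fq'/N\fq'')$. Also $\int_{-\Lambda}^\Lambda\varphi_\fs(u+t)\,dt=1$ for $|u|\le\Lambda/2$. Comparing this integral with the sum, interval by interval, we obtain
\begin{equation}\label{flat}
\int E_{\fs,\fq}(u)\,du\le2\Lambda\,d(\fs).
\end{equation}

\subsection{Medium divisors}
\begin{lem}\label{typeII}
We have $\A(\Theta_1^*)-\B(\Theta_1^*)\ll_\eps2^{-r/12}\,\Omega\log x$.
\end{lem}
\begin{proof}
Let $\fn=\fs\fq\fp\ft\fm$ have size $2+o(1)$, and let $\fd\mid\fm$ have size in $[a,b]$. Then
$$0\le\tfrac12\sz{\fp\ft\fm}-\sz\fd\le\tfrac14-2\sigma\le\sz{\fp\ft}.$$
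The sizes of the divisors of $\fp\ft$ cover $[0,\sz{\fp\ft}]$ with gaps at most $K/4$. Hence $\fp\ft\fm$ has a factorization $\fa\fb$ with $|\sz\fa-\sz\fb|\le K/2$.

For $y$-rough $\fa,\fb$ satisfying this inequality, let $\Theta'(\fa,\fb)$ be $\sum_{\fa\fb=\fp\ft\fm}\Theta_1(\fm)$ divided by the number of such factorizations of $\fa\fb$. Let $\Theta'=0$ otherwise. Then $\Theta'\ll_\eps1$ and
$$\Theta_1^*(\fn)=\sum_{\fn=\fs\fq\fa\fb}\tau(\fs)\Theta'(\fa,\fb).$$
We compare this with
$$\Phi(\fn)=\sum_{\fn=\fs\fq\fa\fb}\tau(\fs)\Theta'(\fa,\fb)\,2\Lambda\varphi_{\fs,\fq}\Bigl(\log\frac{N\fa}{N\fb}\Bigr)=2^{1-r}\Lambda\,\Phi_H(\fn).$$
Here $H(\fa',\fb')$ is the sum of $\Theta'(\fa,\fb)$ over the representations $\fa'=\fs'\fq'\fa$, $\fb'=\fs''\fq''\fb$ in which $\fs'\fs''$ and $\fq'\fq''$ satisfy the conditions on $\fs$ and $\fq$.

The function $H$ is tame, with $\eta=\frac12\min(\eps,2^{-r}K)$. Indeed, the ideals $\fq',\fq'',\fa,\fb$ are composed of primes of size greater than $\eta$, and they determine $\fs',\fs''$. When these primes have distinct sizes, all the conditions are linear inequalities in the sizes; the condition $\sz\fs\le\delta$ reads $\sz{\fq\fa\fb}\ge2-\delta+o(1)$. By Lemma \ref{tame},
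$$\A(\Phi)-\B(\Phi)=o(\log x).$$

It remains to bound the averages of $|\Theta_1^*-\Phi|$. If $\Theta'(\fa,\fb)\ne0$, some $\fp$ divides $\fa$ or $\fb$. Since $E_{\fs,\fq}$ is even,
$$\A(|\Theta_1^*-\Phi|)\ll_\eps\frac1\LL\sum_{n\in I}\frac1n\sum_{\substack{(n+i)=\fs\fq\fp\fc\fb\\ \fc,\fb\ y\text{-rough}}}\tau(\fs)E_{\fs,\fq}\Bigl(\log\frac{N(\fs\fq)N(\fp\fc)^2}{n^2+1}\Bigr).$$
Split the ranges of $\log n$ and $\log N\fp$ into intervals of length at most $\Delta=(\log x)^{-3}$. Replace $E_{\fs,\fq}(u)$ by its supremum within distance $O(\Delta)$ of $u$. This changes its integral by $O(1)$, because $\varphi_{\fs,\fq}'\ll1$.

On each piece the coefficient is now independent of $n$ and $\fp$. On its support, $\fe=\fs\fq\fc$ has size at most $0.96$ and $\sz\fc\ge0.9$. Apply Lemma \ref{sift}, and then sum over $\fc$ using \eqref{rough} and \eqref{flat}. We get
\begin{align*}
\A(|\Theta_1^*-\Phi|)&\ll_\eps\frac\Omega{(\log y)^2}\sum_\fs\frac{\tau(\fs)h(\fs)}{N\fs}\bigl(\Lambda d(\fs)+1\bigr)+o(1)\\
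&\ll_\eps2^{-r/12}\,\Omega\log x,
\end{align*}
by Lemma \ref{div}. For $\B$ the same bound follows by applying \eqref{rough} to both $\fa$ and $\fb$.
\end{proof}

\subsection{End of the proof}
By Lemma \ref{minor} and the prime ideal theorem,
$$\B(\Theta_2^*)=\frac{24}{\pi^3\log x}\sum_{\fs,\fq,\fp,\ft}\frac{\tau(\fs)}{N(\fs\fq\fp\ft)}\bigl(\mathcal D(2-\sz{\fs\fq\fp\ft})+o(1)\bigr),$$
where
$$\mathcal D(w)=\frac1w-\sum_{k=2}^7\frac1{k!}\int\bigl(\#\{j:u_j<a\}-1\bigr)\frac{du_1\cdots du_{k-1}}{u_1\cdots u_k}.$$
The integral runs over the $u_j\ge\zeta$ with sum $w$ and with no subsum in $[a,b]$. As $\sigma\to0$, $\mathcal D(w)$ tends to $\frac47(1-\mathcal C)$ uniformly for $7/4\le w\le7/4+2\sigma$, where $\mathcal C$ is the constant \eqref{const} below. We show in \S3 that $\mathcal C<0.9$. So we can fix $\sigma$ such that $\mathcal D(w)\ge1/20$ in this range.

For small $\eps$ we have $\sum\tau(\fs)/N\fs\ge Z^2/2$, and hence $\B(\Theta_2^*)\gg\eps^2\,\Omega\log x$. Lemmas \ref{typeI} and \ref{typeII} give
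$$\A(\Theta_2^*)\ge\bigl(c\eps^2-O(e^{-\delta/\eps})-O_\eps(2^{-r/12})\bigr)\Omega\log x$$
with $c>0$. This is positive if we take $\eps$ small and then $r$ large. By Lemma \ref{minor} and \eqref{sizem}, some $n\in I$ has $n+i$ divisible by a prime ideal of norm greater than $x^{7/4}$. That norm is a rational prime dividing $n^2+1$. \qed

\section{Computation of the constant $\mathcal C$}
After multiplying the variables by $4$, the constant is
\begin{equation}\label{const}
\mathcal C=\sum_{k=2}^7\frac7{k!}\int\bigl(\#\{j:u_j<3\}-1\bigr)\frac{du_1\cdots du_{k-1}}{u_1\cdots u_k},
\end{equation}
over the $u_j\ge1$ with sum $7$ and with no subsum in $[3,4]$. The function $1/(u_1\cdots u_k)$ is convex, so its mean over a simplex is at most the mean of its values at the vertices.
\begin{itemize}
\item For $k=2$ the integrand vanishes. For $k=6$ the region is empty, since any three variables have sum in $[3,4]$. For $k=7$ it has measure zero.
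\item For $k=3$ with all $u_j<3$, the region is the triangle of area $2$ whose vertices are the permutations of $(3,3,1)$. It contributes at most $\frac76\cdot2\cdot2\cdot\frac19=\frac{14}{27}$.
\item For $k=3$ with some $u_j>4$, there are three copies of the triangle of area $1/2$ with vertices $(1,1,5)$, $(1,2,4)$, $(2,1,4)$. They contribute at most $\frac76\cdot3\cdot\frac12\cdot\frac13(\frac15+\frac18+\frac18)=\frac{21}{80}$.
\item For $k=4$, suppose $u_1\ge\dots\ge u_4$. Then $u_1\le4$, so $u_1<3$. Also $u_2+u_3<3$, since otherwise $u_2+u_3>4$ and $u_4<1$. Thus the three smaller variables have sum greater than $4$ and pairwise sums less than $3$. They lie in the tetrahedron of volume $1/12$ whose vertices are $(\frac32,\frac32,\frac32)$ and the permutations of $(2,1,1)$. There $u_1u_2u_3u_4\ge6$. The four copies contribute at most $\frac7{24}\cdot4\cdot3\cdot\frac1{12}\cdot\frac16=\frac7{144}$.
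\item For $k=5$, the whole simplex $u_j\ge1$ has volume $2/3$, and the product is at least $3$ on it. It contributes at most $\frac7{120}\cdot4\cdot\frac23\cdot\frac13=\frac7{135}$.
\end{itemize}
Therefore $\mathcal C\le\frac{14}{27}+\frac{21}{80}+\frac7{144}+\frac7{135}<0.882$.

\section{Proof of Theorem \ref{bal}}
\subsection{Preliminaries}
This section does not use the parameters of \S2. For $z,w\in\mathbb C$ write $\det(z,w)=\operatorname{Im}\bar zw$. Distinct primitive Gaussian integers of norm at most $Y$ have arguments at least $1/Y$ apart. So the large sieve gives
\begin{equation}\label{ls}
\sum_{|m|\le T}\Bigl|\sum_{\substack{z\ \rm primitive\\ Nz\le Y}}c_ze^{im\arg z}\Bigr|^2\ll(T+Y)\sum|c_z|^2.
\end{equation}
We also use repeatedly the following fact.
\begin{equation}\label{partner}
\parbox{0.8\textwidth}{Given an integer $D$ and a primitive $z$ with $Nz\gg X$, there are $O(1)$ Gaussian integers $w$ with $Nw\ll X$ and $\det(z,w)=D$.}
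\end{equation}
It holds because two such $w$ differ by an integer multiple of $z$.

\begin{prop}\label{core}
Fix $\eta,\delta>0$. Let $\beta$ be a bounded real function supported on the $x^\eta$-rough ideals of size at most $1-\delta$, and put
$$F(z)=\sum_\fd\beta(\fd)\Bigl(1_{\fd\mid z}-\frac1{N\fd}\Bigr).$$
Let $G$ be bounded on the Gaussian integers of norm at most $x^2$, with $G(\varpi w)=G(w)$ for the primes $\varpi$ of norm at most $x^\eta$. Then
$$\sum_{n\in I}\frac1n\sum_{\bar zw=n+i}F(z)G(w)V\Bigl(\log\frac{Nz}{Nw}\Bigr)=o(\LL).$$
\end{prop}
Note that $F$ is bounded and invariant in the same sense as $G$.

\begin{proof}[Deduction of Theorem \ref{bal}]
We may suppose $\eta$ small. By M\"obius inversion, $F(\fa)=\sum_{\fd\mid\fa}\beta(\fd)$ with $\beta\ll_\eta1$ supported on $x^\eta$-rough ideals. Discard the terms with $\sz\fd>1-\delta$. This affects only those $\fa$ whose $x^\eta$-smooth part has size at most $2\delta$. By \eqref{partner} and \eqref{rough}, it changes both averages by $O_\eta(\delta)$. Do the same for $G$.

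Each function is now a bounded constant plus a function of the form in Proposition \ref{core}. Terms containing a function of that form contribute $o(1)$ to $\A$, by the proposition and the symmetry of $V$. They contribute $o(1)$ to $\B$ by the asymptotic formula for the number of ideals.

There remains $H=1$. The number of ideals of norm at most $t$ is $\sim\pi t/4$, so $\B(\Phi_1)\to\frac{12}{\pi^3}(\frac\pi4)^2=\frac3{4\pi}$. On the other hand $\sum_{d\le t}\rho(d)\sim3t/2\pi$, and the fractions $\nu/d$ with $\nu^2+1\equiv0\pmod d$ are equidistributed modulo $1$ (Hooley \cite{H1}). Hence
$$\A(\Phi_1)\to\frac3{2\pi}\int_0^\infty V(2\log t)\frac{dt}t=\frac3{4\pi}.$$
Letting $\delta\to0$ completes the deduction.
\end{proof}

From now on $F$ and $G$ are as in the proposition. Implied constants may depend on $\eta$, $\delta$ and the bounds for $\beta$ and $G$.

Choose $U\in C_c^\infty(1/6,1/3)$ with $\int U(t)\,dt/t=1$. The function
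$$\Psi(s,t)=(st)^{-1/2}U(\sqrt{st})V(\log(s/t))$$
is smooth and supported in $[1/10,1]^2$. Put
$$\Psi_X(z,w)=\Psi\Bigl(\frac{Nz}X,\frac{Nw}X\Bigr)1_{\operatorname{Re}\bar zw>0},\qquad
C_D(X)=\frac1X\sum_{\substack{z,w\ \rm primitive\\ \det(z,w)=D}}F(z)G(w)\Psi_X(z,w).$$
Then $C_D(X)\ll1$, and the sum in the proposition equals $\int_IC_1(X)\,dX/X+O(1)$.

For each prime $\ell\equiv1\pmod4$ fix a Gaussian prime $\varpi_\ell$ of norm $\ell$. Let $C_\ell^*(X)$ be the part of $C_\ell(X)$ with $\varpi_\ell\mid z$. In these terms $w$ is congruent modulo $\ell$ to an integer multiple of $z$, so $\varpi_\ell\mid w$ too. Dividing $z$ and $w$ by $\varpi_\ell$ gives the pairs of determinant $1$ at scale $X/\ell$, except those with a member divisible by $\bar\varpi_\ell$. By \eqref{partner} there are $O(X/\ell^2)$ exceptions. Thus, for $X\in I$ and $\ell\le\log x$,
\begin{equation}\label{dilate}
C_1(X/\ell)=(\ell+1)C_\ell^*(X)+O(1/\ell).
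\end{equation}
We shall show that, on average over $\ell$, the right side is close to $C_\ell(X)$ and that $C_\ell(X)$ is small. All estimates are uniform for $X\in I$.

\subsection{Narrow sectors}
Fix an integer $q$, a class $b\in\Z[i]/(q)$ and $W\in C_c^\infty(0,\infty)$. Write $\sum'$ for a sum over primitive $z\equiv b\pmod q$, and let
$$A(m)={\sum_z}'F(z)W(Nz/X)e^{im\arg z}.$$

\begin{lem}\label{point}
There is $c=c(\eta,\delta)>0$ such that $A(m)\ll X^{1-c}$ for $|m|\le X$.
\end{lem}
\begin{proof}
We first claim that, for $x^{\delta/2}\le Y\le x$, $|m|\le x$ and any $b'$,
\begin{equation}\label{vdc}
\sum_{u\equiv b'\ (q)}W(Nu/Y)e^{im\arg u}=1_{m=0}\frac{\pi Y}{q^2}\int W+O(Y^{1-c_1})
\end{equation}
with $c_1=c_1(\delta)>0$. For $|m|\le Y^{1/4}$ we compare the sum with the integral.

Otherwise choose $2\le k\ll_\delta1$ with $Y^{-3/4}\le|m|Y^{-k/2}\le Y^{-1/4}$. The $k$-th derivative of $m\arg u$ along a horizontal line has absolute value $(k-1)!\,|m||u|^{-k}|\sin(k\arg u)|$. Discard the $O(Y^{1-c_2})$ points with $|\sin(k\arg u)|<Y^{-c_2}$, where $c_2$ is small in terms of $k$. On each line $O(k)$ intervals remain. Van der Corput's $k$-th derivative test \cite[Theorems 5.9, 5.11, 5.13]{Ti} and partial summation save a power of $Y$ on each of them. This proves the claim.

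Now detect primitivity by $\sum_{j\mid z}\mu(j)$. The terms with $j>J=x^{\min(\eta,\delta)/5}$ contribute $O(X/J)$. For $j\le J$ we have $F(jz)=F(z)$. Insert the definition of $F$ and apply \eqref{vdc} with $Y=X/(j^2N\fd)$ and with $Y=X/j^2$. The main terms cancel. The errors are acceptable because $\sum|\beta(\fd)|/N\fd\ll1$.
\end{proof}

\begin{lem}\label{mr}
Fix $0<\kappa<1$ and let $T=X(\log x)^{-\kappa}$. Then $\sum_{|m|\le T}|A(m)|^2=o(X^2)$.
\end{lem}
\begin{proof}
We may suppose that $4\mid q$. In this proof $\varpi$ denotes a Gaussian prime with $\varpi\equiv1\pmod q$ and $\operatorname{Im}\varpi>0$. These primes have distinct prime norms, and their products are primitive. Let $\alpha=c/8$, let $R>2/\alpha$ be a large constant, and write $\|\cdot\|$ for the $\ell^2$ norm over $|m|\le T$. Consider two ranges:
$$(\log x)^{\kappa/R}<N\varpi\le(\log x)^\kappa,\qquad(\log x)^R<N\varpi\le(\log x)^{R^2}.$$
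By the prime ideal theorem for ray classes, the sum $\mathcal H$ of $1/N\varpi$ over either range is $\asymp_q\log R$. Split each range into $O_R(\log\log x)$ intervals $(P,P']$ with $P'\le(1+1/R)P$. Put
$$Q_P(m)=\sum_{P<N\varpi\le P'}e^{im\arg\varpi},\qquad B_P(m)={\sum_z}'F(z)W(PNz/X)e^{im\arg z}.$$

Let $A_j=\mathcal H^{-1}\sum_PQ_PB_P$, summed over the $j$-th range. We claim that
\begin{equation}\label{tk}
\|A-A_j\|^2\ll X^2/\log R+o(X^2).
\end{equation}
A product $\varpi z$ in $A_j$ fails to be primitive only if $\bar\varpi\mid z$. By \eqref{ls}, these terms have norm $O(\sqrt{TX}/N\varpi+X/N\varpi^2)$ for each $\varpi$, and so $o(X)$ in total. A primitive $z\equiv b$ with $\omega(z)$ prime factors $\varpi$ in the range has coefficient $F(z)(W(Nz/X)+O(1/R))\omega(z)/\mathcal H$ in $A_j$, and $Nz\ll X$. The Tur\'an--Kubilius inequality and \eqref{ls} now give \eqref{tk}.

We divide the $m$ into three sets. The first consists of those with $|Q_P(m)|\le P^{1-\alpha}$ for all $P$ in the first range. Since $T\le X/P$, \eqref{ls} shows that $Q_PB_P$ has norm $O(XP^{-\alpha})$ on this set. So $A_1$ has norm $o(X)$ there.

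The second set consists of the other $m$ with $|Q_P(m)|\le P^{1-3\alpha}$ for all $P$ in the second range. Consider those with $|Q_{P_1}(m)|>P_1^{1-\alpha}$ for a given $P_1$ in the first range. For $P$ in the second range let $k=\lceil\log P/\log P_1\rceil$, which is bounded, and let $Y=XP_1^k/P\ge T$. The sum $Q_{P_1}^kB_P$ is supported on $Nz\ll Y$. Its coefficients are $O(\omega_1(z)^k)$, where $\omega_1$ counts the prime factors $\varpi$ in the interval of $P_1$.

The reciprocals of the norms in that interval have a bounded sum, so $\omega_1$ has bounded moments. Hence the coefficients on the ray of a primitive $z$ add up to $O((Y/Nz)^{1/2}(1+\omega_1(z))^k)$, and \eqref{ls} gives $\|Q_{P_1}^kB_P\|^2\ll Y^2\log x$. As $P_1^k\le P^2$, the sum of $|Q_PB_P|^2$ over the $m$ considered is
$$\ll P^{2-6\alpha}P_1^{-2k(1-\alpha)}Y^2\log x\le X^2P^{-2\alpha}\log x\le X^2(\log x)^{-3}.$$
Summing over $P$ and $P_1$, we see that $A_2$ has norm $o(X)$ on the second set.

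For each remaining $m$ we have $|Q_P(m)|>P^{1-3\alpha}$ for some $P$ in the second range. Apply \eqref{ls} to $Q_P^k$ with $k=\lceil\log X/\log P\rceil$. The number of such $m$ is
$$\ll2^kk!\,P^{6\alpha k}\le P^{k(6\alpha+2/R)}\le(XP)^{7\alpha}.$$
So the third set has $O(X^{8\alpha})$ elements. By Lemma \ref{point} it contributes $O(X^{2-c})$ to $\|A\|^2$. We conclude by \eqref{tk}, letting $R\to\infty$.
\end{proof}

Let $\psi\in C_c^\infty(\R)$ be fixed and let $(\log x)^\kappa\le P\le\log x$. Taking angles in $(-\pi,\pi]$, we deduce that
\begin{equation}\label{sector}
\int_0^{2\pi}\Bigl|{\sum_z}'F(z)W\Bigl(\frac{Nz}X\Bigr)\psi\Bigl(\frac XP(\theta-\arg z)\Bigr)\Bigr|^2d\theta=o(P^2).
\end{equation}
Indeed, by Parseval the integral is $\ll(P/X)^2\sum_m|\widehat\psi(mP/X)A(m)|^2$. For $|m|\le X(\log x)^{-\kappa/2}$ we use Lemma \ref{mr}. For larger $m$ we use \eqref{ls} and the decay of $\widehat\psi$.

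\subsection{Prime determinants}
Fix a nonzero $u\in C_c^\infty(1,2)$ with $u\ge0$. Put $\lambda_P(D)=u(D/P)\log D$ if $D$ is prime, and $\lambda_P(D)=0$ otherwise.

\begin{lem}\label{primedet}
Fix $\kappa>0$. Uniformly for $(\log x)^\kappa\le P\le\sqrt{\log x}$,
$$\sum_{\ell\equiv1\ (4)}\lambda_P(\ell)C_\ell(X)=o(P).$$
\end{lem}
\begin{proof}
Fix the class of $z$ modulo $4$. The condition $\det(z,w)\equiv1\pmod4$ then concerns only $w$. Let $f(z)$ be the restriction of $F$ to the primitive $z$ in this class. By Cauchy's inequality in $w$, it suffices to prove that
$$\sum_{z_1,z_2}f(z_1)f(z_2)\mathcal K(z_1,z_2)=o(XP^2),\quad\text{where}\quad
\mathcal K=\sum_w\prod_{j=1}^2\lambda_P(\det(z_j,w))\Psi_X(z_j,w).$$
Only pairs with $\Delta=\det(z_1,z_2)\ll P$ occur. By \eqref{partner} there are $O(X)$ pairs for each $\Delta$, and $\mathcal K\ll P(\log P)^2$. So we may suppose that $|\Delta|>P(\log P)^{-3}$.

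Write $z_2\equiv\nu z_1\pmod\Delta$, with $\nu$ a reduced residue modulo $\Delta$. There are $O(X/|\Delta|)$ pairs with given $\Delta$ and $\nu$. To see this, note that $(\operatorname{Re}z_1,\operatorname{Re}z_2)$ and $(\operatorname{Im}z_1,\operatorname{Im}z_2)$ form a basis of the lattice $\{(s,t):t\equiv\nu s\pmod\Delta\}$, of index $|\Delta|$. The longer vector is a primitive vector of this lattice of length $O(\sqrt X)$. Such vectors have angles $\gg|\Delta|/X$ apart, and the longer vector determines the shorter in $O(1)$ ways.

If $D_j=\det(z_j,w)$ then $w=(D_1z_2-D_2z_1)/\Delta$. This is a Gaussian integer exactly when $D_2\equiv\nu D_1\pmod\Delta$. Hence
$$\mathcal K=\sum_{\substack{P<D_1,D_2\le2P\ \rm prime\\ D_2\equiv\nu D_1\ (\Delta)}}g\Bigl(\frac{D_1}P,\frac{D_2}P\Bigr)\log D_1\log D_2,$$
where $g$ is smooth, supported in $[1,2]^2$, and has $j$-th derivatives $O_j((\log P)^{3j})$. Expand $g$ in the functions $e^{\pi i\xi\cdot t}$, $\xi\in\Z^2$. The coefficients are $\ll(\log P)^{O(1)}(1+|\xi|)^{-6}$, uniformly in $z_1,z_2$.

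Let $\mathcal E_\xi(\Delta,\nu)$ be the last sum with $e^{\pi i\xi\cdot t}$ in place of $g$, minus its expected value $P^2\phi(|\Delta|)^{-1}\int_{[1,2]^2}e^{\pi i\xi\cdot t}dt$. For every $B>0$,
\begin{equation}\label{bdh}
\sum_{0<|\Delta|\ll P}\sum_\nu|\mathcal E_\xi(\Delta,\nu)|^2\ll_B(1+|\xi|)^4P^4(\log P)^{-B}.
\end{equation}
This is the Barban--Davenport--Halberstam argument. Primes dividing $\Delta$ are negligible, and the principal character gives the expected value by the prime number theorem. The other characters give $\sum_\Delta\phi(|\Delta|)^{-1}\sum_\chi|S_1(\chi)S_2(\chi)|^2$, where $S_1,S_2$ are character sums over the primes in $(P,2P]$. A primitive character of conductor $q'$ occurs with total weight $O((\log P)^2/q')$. Conductors up to a large power of $\log P$ are handled by the Siegel--Walfisz theorem. For larger conductors in $(Q,2Q]$, the multiplicative large sieve applied to the product $S_1S_2$ gives $O(Q^{-1}(Q^2+P^2)P^2(\log P)^{O(1)})$. This proves \eqref{bdh}.

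By \eqref{bdh}, the count of pairs and Cauchy's inequality, we may replace $\mathcal K$ by
$$\frac{P^2}{\phi(|\Delta|)}\int g=\frac{|\Delta|}{\phi(|\Delta|)}\,\mathcal J,\qquad
\mathcal J=\int_{\mathbb C}\prod_{j=1}^2u\Bigl(\frac{\det(z_j,w)}P\Bigr)\Psi_X(z_j,w)\,dw\ll P.$$
Write $|\Delta|/\phi(|\Delta|)=\sum_{d\mid\Delta}\mu^2(d)/\phi(d)$. The terms $d>d_0$ contribute $O(XP^2/d_0)$, so it suffices to treat a fixed $d$. We restore the pairs with small $|\Delta|$, at a cost $o(XP^2)$, and split $z_1,z_2$ into classes modulo $q=4d$. By Cauchy's inequality it remains to show that
$$\int_{\mathbb C}\Bigl|{\sum_z}'F(z)u\Bigl(\frac{\det(z,w)}P\Bigr)\Psi_X(z,w)\Bigr|^2dw=o(XP^2).$$
Put $s=Nz/X$, $t=Nw/X$ and $\theta'=X(\arg w-\arg z)/P$. The weight is $\Psi(s,t)u(\sqrt{st}\,\theta')+o(1)$. It can be approximated uniformly by finite sums of products $W(s)W_1(t)\psi(\theta')$ of smooth functions with supports in fixed compact sets. For each $w$ only $O(P)$ primitive $z$ occur, so the estimate follows from \eqref{sector}.
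\end{proof}

\subsection{The entropy decrement}
Fix $0<\kappa<1/4$. Let $k$ run over the integers with $(\log x)^\kappa\le2^k\le\sqrt{\log x}$. Let $\mathcal P_k$ be the set of primes $\ell\equiv1\pmod4$ in $(2^k,2^{k+1}]$. Write $\operatorname{Av}_k$ for the average over $\mathcal P_k$ with weights proportional to $\lambda_{2^k}(\ell)$, and put
$$E_k(X)=\operatorname{Av}_k\bigl((\ell+1)C_\ell^*(X)-C_\ell(X)\bigr).$$

We need one cited result, a case of \cite[Theorem 3.2]{NS}. There is $c>0$ such that, uniformly in $M$ and in the class, the number of matrices of $SL_2(\Z)$ with Euclidean norm at most $T$ in a given class modulo $M$ is
\begin{equation}\label{ns}
\ll T^2/|SL_2(\Z/M\Z)|+T^{2-c}.
\end{equation}

\begin{lem}\label{entropy}
For every $0<\eps<1$,
$$\sum_k\frac{|E_k(X)|}k\ll\eps\sum_k\frac1k+O_\eps(1),$$
with constants independent of $\kappa$, for $x$ sufficiently large.
\end{lem}
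\begin{proof}
\emph{The lattice points.} Let $z_j$, $j\in\Z/J\Z$, be the primitive Gaussian integers of norm at most $X$ in counterclockwise order. Then $J\asymp X$. As for Farey fractions,
$$\det(z_j,z_{j+1})=1,\qquad|z_j+z_{j+1}|>\sqrt X,\qquad z_{j-1}+z_{j+1}=\nu_jz_j,$$
where $\nu_j$ is a positive integer. The angles are acute, so $\nu_j|z_j|\ge|z_{j+1}|$ and hence $\sqrt X/(\nu_j+1)<|z_j|\le2\sqrt X/\nu_j$. The angle $\theta_j$ between $z_j$ and $z_{j+1}$ has sine $1/|z_jz_{j+1}|$. Therefore
\begin{equation}\label{gaps}
1/X\le\theta_j\ll\min\bigl(X^{-1/2},(\nu_j+\nu_{j+1})/X\bigr).
\end{equation}
Choose $j$ uniformly at random. Summing $2\sqrt X/|z|$ over $|z|<2\sqrt X/t$ gives
\begin{equation}\label{tail}
\E\,\nu_j1_{\nu_j>t}\ll1/t\qquad(t\ge1).
\end{equation}
Let $\xi_j$ record $\nu_j$, together with $F(z_j)$, $G(z_j)$ and $Nz_j/X$ rounded down to multiples of $\eps$. Since $\E\nu_j\ll1$, its Shannon entropy satisfies $\HH(\xi_j)\ll_\eps1$.

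For $\ell\in\mathcal P_k$ let $Y_\ell$ be the line in $\mathbb F_\ell^2$ formed by the $(s,t)$ with $\varpi_\ell\mid sz_j+tz_{j+1}$. Let $\mathbf Y_k=(Y_\ell)_{\ell\in\mathcal P_k}$. It takes values in a set $\mathcal Y_k$ with $\prod(\ell+1)$ elements. Put
$$\Xi_k=(\xi_{j+1},\dots,\xi_{j+64\cdot2^k}),\qquad
D_k=\log|\mathcal Y_k|-\HH(\mathbf Y_k\mid\Xi_k,\mathbf Y_{<k}).$$

\emph{The decrement.} We claim that
\begin{equation}\label{dec}
\sum_k2^{-k}D_k\ll_\eps1.
\end{equation}
The product $M$ of all the primes $\ell$ is $x^{o(1)}$. The lines $Y_\ell$ depend only on the matrix $(z_j,z_{j+1})\in SL_2(\Z)$ modulo $M$, and $SL_2(\Z/M\Z)$ acts transitively on the tuples of lines. By \eqref{ns}, each tuple has probability $O(1/\prod_k|\mathcal Y_k|)$. So the nonnegative numbers $\log|\mathcal Y_k|-\HH(\mathbf Y_k\mid\mathbf Y_{<k})$ have a bounded sum.

The rest of $D_k$ is $I_k=\HH(\Xi_k\mid\mathbf Y_{<k})-\HH(\Xi_k\mid\mathbf Y_{\le k})$. The recurrence for the $z_j$ shows that $\Xi_k$ and $\mathbf Y_{\le k}$ determine the value of $\mathbf Y_{\le k}$ at the index $j+64\cdot2^k$. Since the law of $j$ is invariant under shifts,
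$$\HH(\Xi_{k+1}\mid\mathbf Y_{\le k})\le2\HH(\Xi_k\mid\mathbf Y_{\le k})=2\HH(\Xi_k\mid\mathbf Y_{<k})-2I_k.$$
Divide by $2^{k+1}$ and sum over $k$. We get $\sum2^{-k}I_k\le64\HH(\xi_j)$, which proves \eqref{dec}.

\emph{Concentration.} Fix $k$ and put $P=2^k$. By \eqref{gaps}, every pair counted in $C_\ell(X)$, $\ell\in\mathcal P_k$, has the form $(z_m,z_{m'})$ with $0<m'-m\le32P$. Conversely, two points with such indices form an angle $o(1)$.

Let $b_{m,\ell}$ be the sum, over these $m'$ with $\det(z_m,z_{m'})=\ell$, of $F(z_m)G(z_{m'})\Psi(Nz_m/X,Nz_{m'}/X)$ computed with the rounded values. By \eqref{partner} it is bounded, and rounding changes it by $O(\eps)$. Let $\mathbf v_m$ be the coordinate vector of $z_m$ in the basis $z_j,z_{j+1}$. For $j<m\le j+P$, both $b_{m,\ell}$ and $\mathbf v_m$ are functions of $\Xi_k$. For a line $Y\subset\mathbb F_\ell^2$ put
$$Z_\ell(\Xi_k,Y)=\frac1P\sum_{j<m\le j+P}b_{m,\ell}\bigl((\ell+1)1_{\mathbf v_m\in Y}-1\bigr).$$
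Invariance under shifts gives
$$\E\operatorname{Av}_kZ_\ell(\Xi_k,Y_\ell)=\frac XJE_k(X)+O(\eps).$$

For fixed $\Xi_k$, the mean of $Z_\ell(\Xi_k,Y)$ over the $\ell+1$ lines is zero. If two of the $\mathbf v_m$ lie in the same line, then $\ell$ divides their determinant, so the corresponding points form an angle at least $\ell/X$. By \eqref{gaps} it follows that, for every $Y$,
$$Z_\ell(\Xi_k,Y)\ll\bar\nu:=\frac1P\sum_{j<m\le j+P}\nu_m.$$
By convexity and \eqref{tail}, $\E\,\bar\nu1_{\bar\nu>1/\eps}\le2\,\E\max(\nu_j-1/(2\eps),0)\ll\eps$. Thus the variable $Z=1_{\bar\nu\le1/\eps}\operatorname{Av}_kZ_\ell(\Xi_k,Y_\ell)$ satisfies
$$|E_k(X)|\ll|\E Z|+\eps.$$

Suppose for a moment that $\Xi_k$ is fixed and $\mathbf Y_k$ is uniform on $\mathcal Y_k$. Then $Z$ is a sum of $O(P/k)$ independent variables of mean zero, each $O(k/\eps P)$. By Hoeffding's lemma, the mean of $e^{sZ}$ is at most $\exp(O(s^2k/\eps^2P))$ for real $s$.

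Now $D_k$ is the mean relative entropy of the law of $\mathbf Y_k$, given $\Xi_k$ and $\mathbf Y_{<k}$, with respect to the uniform law. The variational inequality for relative entropy therefore gives
$$s\,\E Z\le D_k+O(s^2k/\eps^2P).$$
Taking $s=\pm\eps^3P/k$ we obtain $|E_k(X)|\ll\eps+\eps^{-3}k2^{-k}D_k$. The lemma follows from \eqref{dec}.
\end{proof}

\subsection{End of the proof}
By \eqref{dilate} and Lemma \ref{primedet}, $\operatorname{Av}_kC_1(X/\ell)=E_k(X)+o(1)$, uniformly in $k$ and $X\in I$. Replacing $X$ by $X/\ell$ changes $\int_IC_1(X)\,dX/X$ by $O(\log\ell)=o(\LL)$. Hence
$$\Bigl|\int_IC_1(X)\frac{dX}X\Bigr|\le\int_I|E_k(X)|\frac{dX}X+o(\LL).$$
Average over $k$ with the weights $1/k$, whose sum tends to $\log(1/2\kappa)$. Lemma \ref{entropy} gives
$$\limsup_{x\to\infty}\frac1\LL\Bigl|\int_IC_1(X)\frac{dX}X\Bigr|\ll\eps+\frac{O_\eps(1)}{\log(1/2\kappa)}.$$
Let $\kappa\to0$ and then $\eps\to0$. This proves Proposition \ref{core}, and with it Theorems \ref{bal} and \ref{main}. \qed

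\section{Some remarks about the method}
The exponent $7/4$ was chosen so that the constant in \S3 can be bounded by hand, and it has not been optimized. The argument does not give a positive proportion of $n$, because the weight $\tau(\fs)$ favours values with unusually many prime factors.

We have treated only the polynomial $n^2+1$. The proof depends on reading a factorization of $n+i$ as a basis of a plane lattice. It says nothing about Cilleruelo's conjecture \cite{C} on the least common multiple for polynomials of degree at least three.

\end{document}
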